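# Privately releasing marginals, parities and halfspaces is computationally hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dataset of poly(d) records in {0,1}^d admits a differentially private summary that answers all marginal, parity and halfspace queries. Blum, Ligett and Roth asked whether such a summary can be computed efficiently, naming marginals (conjunctions) and parities. We show that it cannot, under standard assumptions and with no restriction on the form of the summary. For parities and halfspaces, every constant error below 1/2 requires superpolynomial time. For marginals with error α, polynomial time requires d^{Ω(log(1/α))} records. Releasing the sufficient statistics of order-k Markov random fields from a fixed polynomial number of records requires time d^{Ω(k)}. The same method shows that one-way functions make private query release hard on a data universe of size O(n²), where n is the number of records. The exponent 2 is optimal; the previous bound was Õ(n⁷) and assumed indistinguishability obfuscation.

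## 1. Introduction

Zhang, Kamath, Kulkarni and Wu [ZKKW] learn higher-order Markov random fields under differential privacy. One step of their algorithm releases all low-order parities of the data, which are the sufficient statistics of the model. That step takes exponential time or needs an optimization oracle.

It is an instance of the main question left open by Blum, Ligett and Roth [BLR], who asked for an efficient private release mechanism: "Is there such a mechanism for the class of conjunctions? For the class of parity queries?" The case of conjunctions is called a major open problem in [GHRU, TUV, CTUW].

### 1.1 Definitions

A dataset is $X=(x_1,\dots,x_n)\in\mathcal X^n$. A query $q:\mathcal X\to\{0,1\}$ has answer $q(X)=\frac1n\sum_i q(x_i)$.

A *sanitizer* for a query family $\mathcal Q$ consists of two Boolean circuits. A randomized circuit $M$ maps $X$ to an arbitrary string, the *summary*. A deterministic *evaluator* maps a summary and a query to a number in binary. The sanitizer has *error* $\alpha$ if, for every $X$, with probability at least $2/3$ all queries are answered within $\pm\alpha$. Its *size* is the total size of both circuits, counting input wires. Polynomial-time algorithms give polynomial-size sanitizers.

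Fix any constant $\varepsilon>0$. We call $M$ *private* if
$$\Pr[M(X)\in A]\le e^{\varepsilon}\Pr[M(X')\in A]+\frac1{10n}$$
for all sets $A$ and all $X,X'$ differing in one row.

On $\{0,1\}^d$ we consider three families:

- *marginals*, $\mathbf 1[x_S=b]$;
- *parities*, $\mathbf 1[\sum_{i\in S}x_i\text{ is even}]$;
- *halfspaces*, $\mathbf 1[\sum_i w_ix_i>w_0]$, with integers $|w_i|\le d$.

A marginal or parity is *$k$-way* if $|S|\le k$.

### 1.2 Previous results

Private multiplicative weights [HR] needs only $n=\tilde O(\sqrt{\log|\mathcal X|}\,\log|\mathcal Q|/\alpha^2)$ rows. This is $\mathrm{poly}(d)/\alpha^2$ for all three families, but the running time is exponential.

For $k$-way marginals, Thaler, Ullman and Vadhan [TUV] use time and rows $d^{O(\sqrt k\log(1/\alpha))}$. For constant $k$, Dwork, Nikolov and Talwar [DNT] use time $\mathrm{poly}(n,d^k)$ and $\tilde O(d^{\lceil k/2\rceil/2}/\alpha^2)$ rows.

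Known hardness results are of two kinds.

- **Restricted sanitizers.** Marginals are hard if the summary must be a synthetic dataset [UV], or if the data are accessed only by statistical queries [GHRU].
- **Cryptographic queries.** General sanitizers fail on query families that contain the decryption function of a traitor-tracing scheme [DNRRV, KMUZ, GKRW, KMUW]. Such queries can be constant-depth circuits [Ull]. One-way functions suffice if the universe is superpolynomial [KMUW]. Hardness on a universe of size $\tilde O(n^7)$ is known from indistinguishability obfuscation [KMUZ].

To our knowledge, no computational hardness was known for general sanitizers for any of the three families.

### 1.3 Assumptions

A *noisy parity problem* has a random secret $s\in\mathbb F_2^N$. The task is to distinguish samples $(z_i,\langle s,z_i\rangle+e_i)$ from samples $(z_i,r_i)$. Here the $z_i$ are i.i.d., the $e_i$ are i.i.d. Bernoulli$(\eta)$, and the $r_i$ are uniform bits. A circuit *solves* the problem if its two acceptance probabilities differ by more than $1/2$.

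The first three assumptions below are made for every constant $\eta\in(0,1/2)$ and all large $N$.

- **(LPN)** If $z$ and $s$ are uniform, solving the problem requires size $N^{\omega(1)}$ [BFKL].
- **(XOR)** There is $\kappa\in(0,1]$ with the following property for every constant $t\ge3$. If $z$ is uniform of weight $t$ and $s$ is uniform, solving the problem from $N^{\kappa t}$ samples requires size $N^{\omega(1)}$. This is noisy $t$-XOR, or sparse LPN [Ale, ABW]. Known efficient algorithms need about $N^{t/2}$ samples.
- **(SP)** There is $\kappa\in(0,1]$ with the following property for every constant $t$. If $z$ is uniform and $s$ is uniform of weight $t$, solving the problem requires size $N^{\kappa t}$. This is learning sparse parities with noise [FGKP].
- **(PRG)** For some $\tau>0$, there is a pseudorandom generator from $N$ to $N^{1+\tau}$ bits in which each output bit depends on $O(1)$ input bits. Polynomial-size circuits have negligible advantage against it (as assumed, for example, in [JLS]).

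### 1.4 Results

In Theorems 1–4, $d$ is large and $n=n(d)\ge d$. A sanitizer's size is at least $nd$.

**Theorem 1 (parities).** Assume (LPN). For every constant $\alpha<1/2$, a private sanitizer for parities with error $\alpha$ has size $d^{\omega(1)}$.

**Theorem 2 (marginals).**

(a) Assume (XOR). There is $\beta>0$ such that, for every constant $\alpha>0$ and $n\le d^{\beta\log_2(1/\alpha)}$, a private sanitizer for marginals with error $\alpha$ has size $d^{\omega(1)}$.

(b) Assume (PRG). For every constant $a$ there is a constant $\alpha>0$ for which the same conclusion holds when $n\le d^a$.

Under either assumption, then, no polynomial-time algorithm releases marginals from $f(\alpha)\,d^{O(1)}$ rows, for any function $f$.

**Theorem 3 (halfspaces).** Assume (XOR). For every constant $\alpha<1/2$, a private sanitizer for halfspaces with error $\alpha$ has size $d^{\omega(1)}$.

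For $k$-way queries, hardness already holds on the simplest Markov random fields. In the *sign problem*, the rows are i.i.d. from a field with a single interaction:
$$P(x)\propto\exp\Big(\sigma\lambda\prod_{i\in S}(-1)^{x_i}\Big).$$
The sign $\sigma=\pm1$ and the set $S$, with $1\le|S|\le k$, are unknown. One must publish a private summary from which an evaluator who is given $S$ recovers $\sigma$ with probability at least $0.65$. Without privacy, $O_\lambda(1)$ rows form such a summary.

**Theorem 4 ($k$-way queries).**

(a) Assume (SP). There is $\beta>0$ such that, for all constants $k,a\ge1$ and $\lambda>0$, the sign problem requires size $d^{\beta k/a}$ when $n\le d^a$. It requires size $d^{\beta\sqrt k}$ for every $n$. The same bounds hold for private sanitizers for $k$-way parities with constant error below $1/2$, and for $k$-way marginals with error $2^{-k-1}$.

(b) Let $2\le k\le\frac12\log_2d$. A private sanitizer of size $T$ for $k$-way marginals with error $4^{-k}$ yields a circuit of size $T^{O(1)}$ that solves LPN with $\eta=1/4$ in dimension $N=\lfloor k/2\rfloor\lfloor\log_2(d/k)\rfloor$.

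For fixed $a$, the bound for the sign problem is optimal up to the constant in the exponent, because privately selecting the best pair $(S,\sigma)$ takes time $n\,d^{O(k)}$.

Suppose the $2^{O(N/\log N)}$ algorithm for LPN [BKW] is optimal up to the constant in the exponent. Then (b) gives $T\ge d^{\Omega(k/\log\log d)}$ for every $n$, against $d^{O(k)}$ for adding noise to each answer. Hardness $2^{\omega(\sqrt N)}$ already excludes size $\mathrm{poly}(d,1/\alpha)$ for marginals.

The proofs of Theorems 1–4 need only $e^\varepsilon=n^{o(1)}$. They therefore also cover the zero-concentrated privacy used in [ZKKW], with any constant parameter.

**Theorem 5 (small universes).** Assume one-way functions secure against polynomial-size circuits. For every constant $\theta\in(0,1)$ there are universes $\mathcal X_n$ and families $\mathcal Q_n$ of polynomial-time computable queries with
$$|\mathcal X_n|=O(n^2),\qquad \log_2|\mathcal Q_n|\le n^\theta,$$
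such that a private sanitizer for $\mathcal Q_n$ on $n$ rows with error below $1/2$ has size $n^{\omega(1)}$.

An inefficient sanitizer achieves error $o(1)$ here [HR]. Adding Gaussian noise to the histogram gives error $\tilde O(\sqrt{|\mathcal X|\log|\mathcal Q|}/n)$ in time $\mathrm{poly}(n,|\mathcal X|)$ (see [KMUZ]). So the exponent $2$ cannot be lowered.

**What is not proved.** In Theorem 2 the error shrinks as the exponent of $n$ grows, so superpolynomial hardness for marginals at a fixed error such as $0.01$ remains open. For constant $k$ we do not exclude time $d^{O(k)}$ with few rows. The results concern summaries, and do not cover stateful interactive mechanisms.

### 1.5 The idea

Suppose one parity is biased in the data. Changing the rows one at a time reverses the bias. So the released answer must have correlation about $1/n$ with that parity's value on some row. This costs little privacy. But if many more than $n^2$ orthogonal parities had this correlation with the same row, the summary would violate that row's privacy.

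We build datasets with many biased parities, such that an efficient observer who is told one of them cannot detect the others. An efficient sanitizer must treat each parity as if it were the only one, and so it leaks.

The row-by-row hybrid comes from traitor tracing [BSW], and correlation scores come from fingerprinting bounds [BUV]. It was known that tracing with probability about $1/n$ suffices [GKRW], and that security for two ciphertexts suffices [KMUZ, KMUW]. Our tables of encrypted shares resemble those of [CFN] and single-key functional encryption [SS].

The new point is that computational security is needed for only one query, with Parseval's identity doing the rest. Decryption can then be a single parity.

## 2. Accuracy forces correlation, and privacy limits it

Rows are pairs $x=(z,y)$, consisting of a *nonce* $z$ and a *table* $y$ from a finite set $\mathcal Y$. We are given:

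- a distribution on nonce sequences $\mathbf z=(z_1,\dots,z_n)$;
- a distribution on *labels* $c$;
- functions $\chi_c(z,y)\in\{\pm1\}$ that have mean zero over uniform $y$, for every $c$ and $z$.

For $\mu\in[-1,1]^n$, the *ideal experiment* $I(\mu)$ draws $\mathbf z$ and $c$ independently. It then draws the tables independently, with
$$\Pr[y_i=y]=\frac{1+\mu_i\chi_c(z_i,y)}{|\mathcal Y|}.\tag{1}$$
The signs $\chi_c(x_i)$ are thus independent, with means $\mu_i$.

A *test* is a private $M$ together with maps $G_c$ from summaries to $\{\pm1\}$. It has size $T$ if each map $X\mapsto G_c(M(X))$ has a randomized circuit of size $T$. It *detects bias* $\rho\in(0,1]$ if, for both $\sigma=\pm1$, it outputs $\sigma$ with probability at least $0.65$ in $I(\sigma\rho,\dots,\sigma\rho)$. Put
$$V_j=G_c(M(X))\,\chi_c(x_j),\qquad \mu^j=(\underbrace{\rho,\dots,\rho}_{j-1},0,-\rho,\dots,-\rho),\qquad m_0=100e^{2\varepsilon}n^2.$$

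**Lemma 2.1.** If a test detects bias $\rho$, then for some $j$ we have $\mathbb E V_j\ge0.3/n$ in $I(\mu^j)$.

*Proof.* Let $A(\mu)$ be the mean of $G_c(M(X))$ in $I(\mu)$. By (1), $A$ is affine in each coordinate. Its slope in $\mu_j$ is the mean of $V_j$ in the experiment with $\mu_j$ set to $0$. Change the coordinates from $-\rho$ to $\rho$ one at a time. This gives
$$0.6\le A(\rho,\dots,\rho)-A(-\rho,\dots,-\rho)=2\rho\sum_{j=1}^n\mathbb E_{I(\mu^j)}V_j .$$
The claim follows since $\rho\le1$. ∎

**Lemma 2.2.** Fix all rows except row $j$. Draw $x_j$ and $c$ independently, from any distributions such that
$$\mathbb E_{x_j}\big(\mathbb E_c\,f(c)\chi_c(x_j)\big)^2\le 1/m_0\quad\text{for every $\{\pm1\}$-valued } f.\tag{2}$$
Then every test has $\mathbb E V_j\le0.2/n$.

*Proof.* For a summary $\omega$, let
$$Z(\omega,x)=\max\{0,\ \mathbb E_c\,G_c(\omega)\chi_c(x)\}\in[0,1].$$
Let $X^x$ be the dataset whose row $j$ is $x$. Since $c$ is independent of the dataset and of the coins of $M$,
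$$\mathbb EV_j\le\mathbb E_x\mathbb E_M\,Z(M(X^x),x).$$
Fix any row $x^*$. For each fixed $x$, apply privacy to the sets $\{\omega:Z(\omega,x)>v\}$ and integrate over $v\in[0,1]$. This gives
$$\mathbb E_M\,Z(M(X^x),x)\le e^\varepsilon\,\mathbb E_M\,Z(M(X^{x^*}),x)+0.1/n .$$
Now average over $x$. The summary $M(X^{x^*})$ is independent of $x$. For every $\omega$, (2) and Cauchy–Schwarz give $\mathbb E_xZ(\omega,x)\le m_0^{-1/2}$. Hence $\mathbb EV_j\le e^\varepsilon m_0^{-1/2}+0.1/n=0.2/n$. ∎

## 3. The main reduction

A *pad generator* consists of a distribution on nonce sequences $\mathbf z$, a distribution on keys $s$, a function $F(s,z)\in\mathbb F_2$, and a noise rate $\eta\in[0,1/2)$. Its *pad* is the vector
$$p=(F(s,z_i)+e_i)_{i\le n},$$
where $s$ is independent of $\mathbf z$ and the $e_i$ are independent Bernoulli$(\eta)$ bits. Let $\phi\ge1$ bound the circuit size of each $F(s,\cdot)$.

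For positive integers $L,D$, we instantiate Section 2 as follows. Tables lie in $\mathcal Y=\mathbb F_2^{L\times D}$. A label is $c=(u_l,s_l)_{l\le L}$, where the $u_l\in[D]$ are uniform and the $s_l$ are keys, all independent. Set
$$\chi_c(z,y)=(-1)^{\sum_{l=1}^L\left(y(l,u_l)+F(s_l,z)\right)},\qquad \rho=(1-2\eta)^L.\tag{3}$$

**Proposition 3.1.** Suppose $D^L\ge m_0$ and a test of size $T$ detects bias $\rho$. Then a circuit of size $O(T+nLD\phi)$ distinguishes $(\mathbf z,p)$ from $(\mathbf z,\text{uniform})$ with advantage at least $1/(20nLD)$.

*Proof.* Take $j$ from Lemma 2.1. Define the *real experiment* as follows.

1. Draw $\mathbf z$. For each cell $(l,v)\in[L]\times[D]$, draw a key $s_{l,v}$ and form its pad $p_{l,v}\in\mathbb F_2^n$. All pads use the same $\mathbf z$, with independent keys and noise.
2. For each $i\ne j$, draw $b_i\in\mathbb F_2^L$ uniformly subject to $\sum_lb_i(l)=\mathbf 1[i>j]$. Set $y_i(l,v)=p_{l,v}(i)+b_i(l)$.
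3. Draw $y_j$ uniformly.
4. Draw $u\in[D]^L$ uniformly, and let $c=(u_l,s_{l,u_l})_{l\le L}$.

*In the real experiment, $\mathbb EV_j\le0.2/n$.* Condition on steps 1 and 2. The other rows are now fixed, and $x_j$ and $c$ are independent. As $u$ varies, the $D^L$ functions $y\mapsto\chi_c(z_j,y)$ are distinct characters of $\mathcal Y$, up to sign. They are orthonormal, so the left side of (2) equals $D^{-L}$. Lemma 2.2 applies.

*Replacing the unopened pads gives the ideal experiment.* Call the cells $(l,u_l)$ *opened*. Replace the pad of every other cell by an independent uniform vector. All unopened table entries become independent uniform bits.

Condition on $\mathbf z$ and $c$. The tables are then independent, and $y_j$ is uniform. For $i\ne j$, the decrypted opened entries
$$\big(y_i(l,u_l)+F(s_{l,u_l},z_i)\big)_{l\le L}$$
equal $b_i+e$, where $e$ has $L$ independent Bernoulli$(\eta)$ coordinates. Since $\mathbb E(-1)^{\sum_le_l}=\rho$, every $w\in\mathbb F_2^L$ satisfies
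$$\Pr[b_i+e=w]=2^{1-L}\Pr\Big[\sum_le_l=\sum_lw_l+\mathbf 1[i>j]\Big]=2^{-L}\big(1+\mu^j_i(-1)^{\sum_lw_l}\big).$$
This is the law (1). So the modified experiment is exactly $I(\mu^j)$, in which $\mathbb EV_j\ge0.3/n$.

*The distinguisher.* As $V_j=\pm1$, the probability that $V_j=1$ differs by at least $1/(20n)$ between the two experiments. Fix a value of $u$ that preserves this gap, and replace the unopened pads one at a time. Some step changes the probability by at least $1/(20nLD)$.

The key and noise of the pad replaced in that step are used nowhere else. In particular, that key is not part of $c$. Given a challenge $(\mathbf z,p)$, use $p$ as that pad, generate everything else as in that step, and output $V_j$. Fix the remaining randomness by averaging. The resulting circuit evaluates $F$ at most $nLD+L$ times and runs the test once. ∎

For a noisy parity problem, take $F(s,z)=\langle s,z\rangle$. Then (3) is a single parity of $x=(z,y)\in\mathbb F_2^{N+LD}$:
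$$\chi_c(x)=(-1)^{\langle\bar c,x\rangle},\qquad \bar c=\big(s_1+\dots+s_L,\ \text{indicator of the opened cells}\big).\tag{4}$$

**Corollary 3.2.** For each of the three noisy parity problems of Section 1.3, the hypotheses of Proposition 3.1 give a circuit that solves the problem. It uses $O(n^3L^2D^2)$ samples and has size $O\big((nLD)^2(T+nLDN)\big)$.

*Proof.* Take $O((nLD)^2)$ batches of $n$ samples, and rerandomize the secret in each batch. If the secret is uniform, add $\langle s',z\rangle$ to the last bit of each sample, with a fresh uniform $s'$ for each batch. If the secret has weight $t$, apply a fresh random permutation to the coordinates.

Under either hypothesis the batches are now independent instances. Run the distinguisher on each batch, and compare the acceptance frequency with the midpoint of its two acceptance probabilities. By Hoeffding's inequality the result is correct with probability $0.9$. Fix the coins by averaging. ∎

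## 4. Proofs of Theorems 1–4

It remains to turn sanitizers into tests.

**Lemma 4.1.** Let $\psi$ map rows to $\{0,1\}^d$. Suppose that for every $c$, the function $\mathbf 1[\chi_c(x)=1]$ is a sum of at most $W$ functions $q(\psi(x))$ with $q\in\mathcal Q$. Suppose $\gamma:=\rho/2-W\alpha$ is positive and $n\gamma^2\ge3$. Then a private sanitizer for $\mathcal Q$ with error $\alpha$ and size $T$ gives a test that detects bias $\rho$. Its size is $O(WT)$ plus the cost of $n$ evaluations of $\psi$.

*Proof.* Apply $\psi$ to each row and run the sanitizer. This is private. Let $G_c=1$ exactly when the answers to the relevant queries sum to more than $1/2$.

In $I(\sigma\rho,\dots,\sigma\rho)$, the indicators $\mathbf 1[\chi_c(x_i)=1]$ are independent with mean $(1+\sigma\rho)/2$. The test errs only if the sanitizer fails, or if their average deviates by at least $\gamma$ in the direction of $-\sigma$. This has probability at most $1/3+e^{-2n\gamma^2}<0.35$. ∎

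Below, encodings shorter than $d$ bits are filled out with zeros.

### Proof of Theorem 1

Suppose the size is at most $d^a$, for a constant $a\ge1$ and infinitely many $d$. Then $n\le d^a$. Use the LPN pad generator with
$$L=\lceil2a\rceil+1,\qquad D=\lfloor d/(2L)\rfloor,\qquad N=d-LD.\tag{5}$$
For large $d$ we have $D^L\ge m_0$. Choose a constant $\eta>0$ with $\rho>2\alpha$.

By (4), Lemma 4.1 applies with $\psi$ the identity and $W=1$. Corollary 3.2 then solves LPN in dimension $N\ge d/2$ with polynomial size, contradicting (LPN). ∎

### Proof of Theorem 2

We may take $a\ge1$ to be an integer. Let $n\le d^a$ and $L=2a+1$, and suppose the sanitizer has polynomial size for infinitely many $d$.

Following [DS, DV], encode positions $v_1,\dots,v_t\in[N]$ as $t$ blocks of $N$ bits, with block $h$ the indicator vector of $v_h$. For any $A\subseteq[N]$, the event $v_h\in A$ is then a marginal: it says that block $h$ vanishes outside $A$.

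**(a)** Use the XOR pad generator with
$$\eta=\tfrac14,\qquad t=\lceil(3a+3)/\kappa\rceil,\qquad N=D=\lfloor d/(t+L)\rfloor .$$
Then $\rho=2^{-L}$, and $D^L\ge m_0$ for large $d$. Let $\psi(z,y)$ encode the support $v_1<\dots<v_t$ of $z$ as above, followed by $y$.

Write $s=s_1+\dots+s_L$. Then $\chi_c(x)=1$ exactly when the bits
$$s(v_1),\dots,s(v_t),\ y(1,u_1),\dots,y(L,u_L)$$
have even sum. Each assignment to these bits is a marginal of $\psi(x)$. So Lemma 4.1 applies with $W=2^{t+L-1}$ and $\gamma\ge\rho/4$, provided $\alpha\le2^{-(t+2L+1)}$.

Corollary 3.2 gives a polynomial-size solver that uses $O(N^{3a+2})\le N^{\kappa t}$ samples. This contradicts (XOR).

Finally, $t+2L+1\le Ka$ for $K=6/\kappa+8$. Given $\alpha$, take $a=\lfloor\log_2(1/\alpha)/K\rfloor$ and $\beta=1/(2K)$. If $\beta\log_2(1/\alpha)<1$, the range of $n$ in the theorem is empty. Otherwise $a\ge\beta\log_2(1/\alpha)$, as required.

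**(b)** Composing the generator with itself a constant number of times gives a generator with at least $N^{a+1}$ outputs and some constant locality $t$. Take $N=D=\lfloor(d-2^t)/(t+L)\rfloor$. For large $d$, we have $n\le N^{a+1}$ and $D^L\ge m_0$.

Let the nonce $z_i$ describe the $i$-th output bit, by its $t$ input positions and its truth table. Let $F(s,z)$ be the value of that bit on a uniform seed $s$. Take $\eta=0$, so $\rho=1$. Let $\psi$ list the encoded positions, the truth table and $y$.

The value $\chi_c(x)$ is determined by the truth table, the $t$ vectors $(s_1(v_h),\dots,s_L(v_h))$, and the $L$ opened entries. Each assignment to these is a marginal of $\psi(x)$. So Lemma 4.1 applies with $W=2^{2^t+tL+L}$ and $\alpha=1/(4W)$.

Proposition 3.1 now gives a polynomial-size distinguisher for the generator with inverse polynomial advantage. This contradicts (PRG). ∎

### Proof of Theorem 3

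We use Daniely's observation [Dan] that a parity agrees with a low-degree polynomial threshold function on typical inputs.

Suppose the size is at most $d^a$, for an integer $a\ge1$ and infinitely many $d$. Put $\gamma=(1/2-\alpha)/3$. Choose a constant $t$ so large that
$$r:=\big\lceil\sqrt{t\ln(400/\gamma)}\,\big\rceil\quad\text{satisfies}\quad\kappa t>6ra+2 .$$
Let $N$ be the largest integer with $((t+1)N+1)^{2r}\le d$. Then $d=O(N^{2r})$ and $n=O(N^{2ra})$.

Use the XOR pad generator with $L=t$ and $D=N$. Since $t>4ra$, we have $D^L\ge m_0$ for large $d$. Choose the constant $\eta>0$ so that $\rho/2=\alpha+2\gamma$.

Let $w(x)=\sum_i\bar c(i)x(i)$, summed over the integers, so that $\chi_c(x)=(-1)^{w(x)}$. The polynomial
$$g(w)=\pm\prod_{i=t-r}^{t+r-1}(2w-2i-1)$$
alternates in sign on the integers in $[t-r,t+r]$. Choose its sign so that it is positive on the even ones.

Let $\psi(x)$ list all monomials of degree at most $2r$ in the $(t+1)N$ bits of $x$. There are at most $d$ of them. The event $g(w(x))>0$ is a halfspace in $\psi(x)$, with integer weights bounded by a constant. It agrees with the event $\chi_c(x)=1$ whenever $|w(x)-t|\le r$.

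In $I(0,\dots,0)$, each $w(x_i)$ is Binomial$(2t,1/2)$, because $s_1+\dots+s_L$ and $y_i$ are uniform. By (1), the probability of each pair $(c,x_i)$ is at most twice as large in any $I(\mu)$. Hence
$$\Pr[\,|w(x_i)-t|>r\,]\le4e^{-r^2/t}\le\gamma/100 .$$
By Markov's inequality, with probability at least $0.99$ the two events disagree on at most a $\gamma$ fraction of the rows.

The test applies $\psi$, runs the sanitizer, and compares the answer for this halfspace with $1/2$. As in Lemma 4.1, it errs with probability at most $1/3+0.01+e^{-2n\gamma^2}$, which is below $0.35$ for large $d$.

Corollary 3.2 gives a solver of size $\mathrm{poly}(N)$ that uses $O(N^{6ra+2})\le N^{\kappa t}$ samples. This contradicts (XOR). ∎

### Proof of Theorem 4

**(a)** Let $\beta=\kappa/33$, and consider a solution to the sign problem of size $T\ge nd$. If $k<16a$, then $T\ge d\ge d^{\beta k/a}$. So assume $k\ge16a$.

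Use the parameters (5), for which $L\le4a$. Use the SP pad generator with
$$t=\lfloor k/L\rfloor-1\ge k/(8a).$$
The vector $\bar c$ in (4) is nonzero and has weight at most $L(t+1)\le k$. Choose $\eta$ so that $\rho=\tanh\lambda$.

Given $c$, the rows in $I(\sigma\rho,\dots,\sigma\rho)$ are i.i.d. with law
$$2^{-d}(1+\sigma\rho\chi_c(x))\ \propto\ \exp(\sigma\lambda\chi_c(x)).$$
This is the usual identification of a noisy parity with a Markov random field (see [KM]). So the solution is a test that detects bias $\rho$.

Corollary 3.2 solves the sparse parity problem with size $O(T^4)$. By (SP), $T=\Omega(N^{\kappa t/4})$, so $T\ge d^{\beta k/a}$ for large $d$.

For unrestricted $n$, take $a=\sqrt k$. Either $T\ge n>d^{\sqrt k}$, or the bound just proved applies.

For sanitizers, Lemma 4.1 supplies a test of size $O(T)$, once $\rho$ is chosen close enough to $1$. Take $W=1$ for parities. Take $W=2^{k-1}$ for marginals, with one marginal for each even pattern on the support of $\bar c$.

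**(b)** Put $L=\lfloor k/2\rfloor$, $r=\lfloor\log_2(d/k)\rfloor$ and $D=2^r$. Then $N=Lr$ and $D^L=2^N$.

If $2^N<m_0$, trying all secrets already solves LPN with size $T^{O(1)}$. Otherwise use the LPN pad generator with $\eta=1/4$, so that $\rho=2^{-L}$.

Let $\psi(z,y)$ split $z$ into $L$ blocks of $r$ bits, list all $2^r$ parities of each block, and append $y$. This takes $2LD\le d$ bits. By (4), $\chi_c$ is a parity of $2L\le k$ coordinates of $\psi(x)$. So $\mathbf 1[\chi_c=1]$ is a sum of $W=2^{2L-1}$ $k$-way marginals.

We have $W4^{-k}\le\rho/4$. Therefore $\gamma\ge2^{-L-2}$ and $n\gamma^2\ge\sqrt d/16\ge3$. Apply Lemma 4.1 and Corollary 3.2. Each of $n,L,D,N,W$ is at most $T$, so the solver has size $T^{O(1)}$. ∎

## 5. Proof of Theorem 5

In Section 3, the orthogonality in (2) came from a long random table. Here it comes from the nonce, which lets the table have constant size.

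Set
$$L=\lceil8/\theta\rceil,\qquad B=\big\lceil(m_0+n)^{1/L}\big\rceil,\qquad \ell=\lceil n^{\theta/2}\rceil .$$
One-way functions give a pseudorandom function $F:\{0,1\}^\ell\times[B]^L\to\mathbb F_2$ [HILL, GGM]. That is, oracle circuits of size $\mathrm{poly}(\ell)=\mathrm{poly}(n)$ distinguish $F(s,\cdot)$, for uniform $s$, from a random function with only negligible advantage.

**The universe and queries.** A row is $(z,y)$, where $z=(z^1,\dots,z^L)\in[B]^L$ and $y:[L]\times\mathbb F_2\to\mathbb F_2$. So $|\mathcal X_n|=4^LB^L=O(n^2)$.

A label $c$ consists of a bit $h(l,v)$ and a key $s_{l,v}$ for each $(l,v)\in[L]\times[B]$. Its length is $LB(\ell+1)=O(n^{3\theta/4})$, which is at most $n^\theta$ for large $n$. Define
$$\chi_c(z,y)=(-1)^{\sum_{l}\left(y(l,\,h(l,z^l))+F(s_{l,z^l},\,z)\right)},$$
and let $\mathcal Q_n$ consist of the queries $\mathbf 1[\chi_c=1]$.

**The ideal experiment.** Let $c$ be uniform, let $\mathbf z$ be a uniform sequence of $n$ distinct nonces, and let $\rho=1$. In $I(\sigma,\dots,\sigma)$, every row has $\chi_c=\sigma$. So a private sanitizer with error below $1/2$ gives a test that detects bias $1$. Take $j$ from Lemma 2.1.

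**The real experiment.** Draw $\mathbf z$ as above, and draw independent keys $s_{l,v,u}$ for $(l,v,u)\in[L]\times[B]\times\mathbb F_2$. For $i\ne j$, draw $b_i\in\mathbb F_2^L$ uniformly subject to $\sum_lb_i(l)=\mathbf 1[i>j]$. Draw $b_j$ uniformly. Set
$$y_i(l,u)=F(s_{l,z_i^l,u},\,z_i)+b_i(l)+u\cdot\mathbf 1[i=j].$$
Finally draw $h$ uniformly, and let $c$ consist of $h$ and the keys $s_{l,v}=s_{l,v,h(l,v)}$.

Condition on all keys $s_{l,v,u}$, all $b_i$, and all nonces except $z_j$. This fixes every row except row $j$. The nonce $z_j$ is uniform on $B^L-n+1\ge m_0$ values and is independent of $h$. Moreover
$$\chi_c(x_j)=(-1)^{\sum_lb_j(l)}\,(-1)^{\sum_lh(l,z_j^l)} .$$
Distinct values of $z_j$ give distinct characters of $h$. By Parseval's identity, the squares of $\mathbb E_h\,f(c)\chi_c(x_j)$ sum to at most $1$ over these values. So (2) holds, and Lemma 2.2 gives $\mathbb EV_j\le0.2/n$.

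**Comparing the two.** Replace the $LB$ functions $F(s_{l,v,1+h(l,v)},\cdot)$, whose keys are not in $c$, by independent random functions. The nonces are distinct, so the entries $y_i(l,1+h(l,z_i^l))$ become independent uniform bits.

The other entries of row $i$ decrypt to $b_i$ when $i\ne j$. Those of row $j$ decrypt to $b_j+(h(l,z_j^l))_{l\le L}$, which is uniform. So the modified experiment is exactly $I(\mu^j)$, in which $\mathbb EV_j\ge0.3/n$.

Now replace the $LB$ functions one at a time. As in Proposition 3.1, some step distinguishes $F$ from a random function with advantage at least $1/(20nLB)$. If the sanitizer had polynomial size for infinitely many $n$, this would contradict the security of $F$. ∎

## References

- [ABW] B. Applebaum, B. Barak, A. Wigderson. Public-key cryptography from different assumptions. STOC 2010.
- [Ale] M. Alekhnovich. More on average case vs approximation complexity. FOCS 2003.
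- [BFKL] A. Blum, M. Furst, M. Kearns, R. Lipton. Cryptographic primitives based on hard learning problems. CRYPTO 1993.
- [BKW] A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. JACM 2003.
- [BLR] A. Blum, K. Ligett, A. Roth. A learning theory approach to non-interactive database privacy. STOC 2008; full version arXiv:1109.2229, §8.
- [BSW] D. Boneh, A. Sahai, B. Waters. Fully collusion resistant traitor tracing with short ciphertexts and private keys. EUROCRYPT 2006.
- [BUV] M. Bun, J. Ullman, S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC 2014.
- [CFN] B. Chor, A. Fiat, M. Naor. Tracing traitors. CRYPTO 1994.
- [CTUW] K. Chandrasekaran, J. Thaler, J. Ullman, A. Wan. Faster private release of marginals on small databases. ITCS 2014.
- [Dan] A. Daniely. Complexity theoretic limitations on learning halfspaces. STOC 2016.
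- [DNRRV] C. Dwork, M. Naor, O. Reingold, G. Rothblum, S. Vadhan. On the complexity of differentially private data release. STOC 2009.
- [DNT] C. Dwork, A. Nikolov, K. Talwar. Efficient algorithms for privately releasing marginals via convex relaxations. arXiv:1308.1385.
- [DS] A. Daniely, S. Shalev-Shwartz. Complexity theoretic limitations on learning DNF's. COLT 2016.
- [DV] A. Daniely, G. Vardi. From local pseudorandom generators to hardness of learning. COLT 2021.
- [FGKP] V. Feldman, P. Gopalan, S. Khot, A. Ponnuswami. New results for learning noisy parities and halfspaces. FOCS 2006.
- [GGM] O. Goldreich, S. Goldwasser, S. Micali. How to construct random functions. JACM 1986.
- [GHRU] A. Gupta, M. Hardt, A. Roth, J. Ullman. Privately releasing conjunctions and the statistical query barrier. STOC 2011.
- [GKRW] R. Goyal, V. Koppula, A. Russell, B. Waters. Risky traitor tracing and new differential privacy negative results. CRYPTO 2018.
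- [HILL] J. Håstad, R. Impagliazzo, L. Levin, M. Luby. A pseudorandom generator from any one-way function. SICOMP 1999.
- [HR] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
- [JLS] A. Jain, H. Lin, A. Sahai. Indistinguishability obfuscation from well-founded assumptions. STOC 2021.
- [KM] A. Klivans, R. Meka. Learning graphical models using multiplicative weights. FOCS 2017.
- [KMUW] L. Kowalczyk, T. Malkin, J. Ullman, D. Wichs. Hardness of non-interactive differential privacy from one-way functions. CRYPTO 2018.
- [KMUZ] L. Kowalczyk, T. Malkin, J. Ullman, M. Zhandry. Strong hardness of privacy from weak traitor tracing. TCC 2016-B.
- [SS] A. Sahai, H. Seyalioglu. Worry-free encryption: functional encryption with public keys. CCS 2010.
- [TUV] J. Thaler, J. Ullman, S. Vadhan. Faster algorithms for privately releasing marginals. ICALP 2012.
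- [Ull] J. Ullman. Answering $n^{2+o(1)}$ counting queries with differential privacy is hard. STOC 2013.
- [UV] J. Ullman, S. Vadhan. PCPs and the hardness of generating private synthetic data. TCC 2011.
- [ZKKW] H. Zhang, G. Kamath, J. Kulkarni, Z. S. Wu. Privately learning Markov random fields. ICML 2020.
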